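\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qb}{\bar{\Q}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SU}{\mathbf{SU}}
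\newcommand{\iso}{\overset{\sim}{\longrightarrow}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[The integral Hodge conjecture along a Shimura curve]{The integral Hodge conjecture fails along a Shimura curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a principally polarised abelian variety over $\overline{\Q(t)}$ for which the integral Hodge and Tate conjectures fail, both in codimension $2$ and for $1$-cycles. The counterexamples known so far among abelian varieties were obtained from degenerations in at least nine parameters. Ours depends on one parameter and does not degenerate: it is the generic fibre of an abelian scheme over a compact Shimura curve. The obstruction comes from comparing its formal groups at several $2$-adic places.
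\end{abstract}
\keywords{Abelian varieties, algebraic cycles, integral Hodge conjecture, Shimura curves}
\subjclass[2020]{14C30, 14C25, 14K15, 14G35}
\maketitle

\tableofcontents

\section*{Introduction}

In \cite{egfs}, Engel, de Gaay Fortman and Schreieder disproved the integral Hodge conjecture for abelian varieties. They showed that, on a very general principally polarised complex abelian variety $(A,\theta)$ of dimension $g\ge 4$, no odd multiple of $\theta^c/c!$ is algebraic for $2\le c\le g-1$. Engel and Schreieder then found obstructions at larger primes \cite{es}, and Milne deduced counterexamples to the integral Tate conjecture \cite{milne}. These results rest on maximal degenerations attached to regular matroids which are not cographic. There is one parameter for each element of the matroid, hence at least nine, and the conclusion concerns the very general fibre.

This leaves two questions open.

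\begin{enumerate}
\item\label{q1} Over which algebraically closed fields of characteristic $0$ do such abelian varieties exist? For arbitrary smooth projective varieties, the classical counterexamples can be realised over $\Qb$, by work of Hassett--Tschinkel and Totaro \cite{totaro1}.
\item\label{q2} Can the conjecture fail for an abelian variety which has no degeneration at all?
\end{enumerate}

We settle Question \ref{q1} for every field except $\Qb$, and answer Question \ref{q2} positively.

\begin{Thm}\label{t1} There exist a smooth connected projective curve $C$ over $\Qb$ and a principally polarised abelian scheme $\sA\to C$ of relative dimension $26$ with the following property. If $(A,\theta)$ is the geometric generic fibre, the image of $\theta^2/2$ in $H^4(A,\Z/2(2))$ is not the class of an algebraic cycle.
\end{Thm}

The curve $C$ is a finite cover of a unitary Shimura curve, and $A$ has potentially good reduction at every discrete valuation (Lemma \ref{l4}).

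\begin{Thm}\label{t2} a) For every $s\in C(\C)-C(\Qb)$, no odd multiple of $\theta^2/2$ or of the minimal class $\theta^{25}/25!$ is algebraic on $\sA_s$. Thus the integral Hodge conjecture fails for $\sA_s$ in codimension $2$ and for $1$-cycles, and $\sA_s$ is not a direct factor of a product of Jacobians.\\
b) Let $g\ge 26$. Over any algebraically closed field of characteristic $0$ which is not algebraic over $\Q$, there is a principally polarised abelian variety of dimension $g$ for which neither $\theta^2/2$ nor $\theta^{g-1}/(g-1)!$ is a $\Z_2$-linear combination of classes of algebraic cycles.
\end{Thm}

We do not know what happens over $\Qb$: see Section \ref{s5}.

Theorem \ref{t1} is deduced from a necessary condition for algebraicity which makes sense for any abelian variety $A$ over a finitely generated field $K$ of characteristic $0$. Let $G=\Gal(\bar K/K)$, let $T$ be the $2$-adic Tate module of $A$ and let $V=T\otimes\Q$. A class in $H^4(A_{\bar K},\Z_2(2))$ is an alternating $4$-linear form on $T$. A homologically trivial cycle $Z$ of codimension $2$ on $A$ has an Abel--Jacobi class
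\[\AJ(Z)\in H^1(G,\Hom(\Lambda^3V,\Q_2(2))).\]

Call a triple $(a,b,c)\in T^3$ \emph{multiplicative} if there exist an embedding $\bar K\to \Qb_2$ and a finite extension $k\subset \Qb_2$ of $\Q_2$, containing the image of $K$, such that $A_k$ has good reduction and the inertia group of $k$ acts on $a,b,c$ by the cyclotomic character. The embedding may depend on the triple. Call a function \emph{alternating} if it changes sign when two arguments are exchanged and vanishes when two arguments are equal; no linearity is implied.

\begin{Thm}\label{t3} Let $Z$ be a cycle of codimension $2$ on $A$, with class $\alpha\in H^4(A_{\bar K},\Z_2(2))$. Let $U\subseteq \Lambda^3V$ be a $G$-stable subspace such that $\AJ(Z-[-1]^*Z)$ maps to $0$ in $H^1(G,\Hom(U,\Q_2(2)))$. Then there is an alternating function $h:T^3\to \Q_2/\Z_2$ such that
\begin{equation}\label{eq0}
h(a+a',b,c)=h(a,b,c)+h(a',b,c)+\tfrac12\alpha(a,a',b,c)
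\end{equation}
for all $a,a',b,c\in T$, and such that $h(a,b,c)=0$ for every multiplicative triple with $a\wedge b\wedge c\in U$.
\end{Thm}

The point is that one function $h$ serves for all $2$-adic places at once. In our example, the hypothesis holds for a large subspace $U$ and for all $Z$, because the Shimura curve comes from a hermitian form which is definite at all real places but one. For the same reason, there are many multiplicative triples. We then choose $T$, by means of the root system $D_4$, in such a way that the conditions on $h$ become contradictory.

Several ideas are borrowed. The local argument is a version of that of Bloch and Esnault \cite{be}, who used reduction modulo $p$ and logarithmic differential forms to bound the coniveau filtration; see also Totaro \cite{totaro2} for an application to abelian threefolds. That the vanishing of Abel--Jacobi invariants in a family can restrict integral cycle classes goes back to Griffiths and Harris \cite{gh}, and vanishing theorems of this kind for hypersurfaces are due to Green \cite{green} and Voisin. Finally, $h$ is a $2$-adic analogue of a differential character of Cheeger and Simons \cite{cs}, with curvature $\alpha$.

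\section{Notation}\label{s1}

We take $\Qb\subset\C$, and fix a generator of $\Z_2(1)$. We use it to identify $\Z_2(i)$ with $\Z_2$ as a group; Galois groups act on it by $\chi^i$, where $\chi$ is the cyclotomic character. Cochains of profinite groups are inhomogeneous and continuous.

Let $T$ be a free $\Z_2$-module of finite rank, acting trivially on $M=\Z/2^n$, $\Z_2$ or $\Q_2$. We write $\Alt^j(T,M)=\Hom_{\Z_2}(\Lambda^jT,M)$. For a cochain $f\in C^j(T,M)$, put
\[\alt(f)(a_1,\dots,a_j)=\sum_{s\in \mathfrak{S}_j}\operatorname{sgn}(s)f(a_{s(1)},\dots,a_{s(j)}).\]
This is an alternating function. Since $H^*(T,M)$ is the exterior algebra on $H^1(T,M)$, the restriction of $\alt$ to cocycles induces an isomorphism
\begin{equation}\label{eq1}
H^j(T,M)\iso \Alt^j(T,M).
\end{equation}
If $\theta$ is an alternating bilinear form, the class $\theta^2/2$ corresponds to
\[\Pf(a,b,c,d)=\theta(a,b)\theta(c,d)-\theta(a,c)\theta(b,d)+\theta(a,d)\theta(b,c).\]

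Let now $A,K,G,T$ be as in Theorem \ref{t3}. The coverings $[2^m]:A_{\bar K}\to A$ form a pro-étale Galois covering with group $T\rtimes G$. Its total space has no higher cohomology with coefficients in $\Z/2^n$, because $[2^m]^*$ kills $H^{>0}(A_{\bar K},\Z/2^n)$ for $m\ge n$. Therefore
\begin{equation}\label{eq2}
H^*(A,\Z/2^n(2))=H^*(T\rtimes G,\Z/2^n(2)).
\end{equation}
We write $\cl_n(Z)$ for the class in this group of a cycle $Z$ of codimension $2$. If $Z$ is homologically trivial, the Hochschild--Serre spectral sequence sends $\cl_n(Z)$ to an element of $H^1(G,\Alt^3(T,\Z/2^n(2)))$. These elements define a class in
\[\varprojlim_n H^1(G,\Alt^3(T,\Z/2^n(2)))=H^1(G,\Alt^3(T,\Z_2(2))),\]
where the equality holds because the groups $H^0$ are finite. By definition, $\AJ(Z)$ is the image of this class with coefficients $\Q_2(2)$.

\section{Technical lemmas}\label{s2}

\subsection{Cocycles on a semi-direct product}\label{s2.1} Let $G$ be any profinite group, acting continuously and linearly on $T$ and on $M=\Z_2$. Write $M_\Q=M\otimes\Q$. Consider the double complex
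\[D^{i,j}=C^i(G,C^j(T,M))\]
of continuous maps $G^i\times T^j\to M$. Its total differential is $\delta+(-1)^id$, where $\delta$ and $d$ are the differentials for $G$ and $T$. The complex $D/2^n$ computes $H^*(T\rtimes G,M/2^n)$, and its filtration by $i$ gives the Hochschild--Serre spectral sequence. All this is functorial in $(T,G)$. As $D=\varprojlim D/2^n$ with surjective transition maps, any compatible system of classes in the groups $H^4(T\rtimes G,M/2^n)$ is represented by a $4$-cocycle of $D$.

Let $\xi$ be a $4$-cocycle of $D$, with components $\phi\in D^{0,4}$ and $\psi=(\psi_g)\in D^{1,3}$. Then
\begin{equation}\label{eq3}
d\phi=0,\quad g\phi-\phi=d\psi_g,\quad g\psi_{g'}-\psi_{gg'}+\psi_g\in dC^2(T,M).
\end{equation}
Hence $\alpha=\alt(\phi)$ belongs to $\Alt^4(T,M)^G$. The multilinear function $\alpha/24$ is a $G$-invariant cocycle on $T$ with values in $M_\Q$, and $\alt(\alpha/24)=\alpha$. By \eqref{eq1}, there is a $\beta\in C^3(T,M_\Q)$ such that
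\[\phi=\alpha/24+d\beta.\]
We call $\beta$ a \emph{primitive} of $\xi$. By \eqref{eq3}, $\psi_g-g\beta+\beta$ is a cocycle on $T$. We set
\begin{align*}
u_\beta(g)&=\alt(\psi_g-g\beta+\beta)\in \Alt^3(T,M_\Q),\\
h_\beta&=\alt(\beta)\bmod M.
\end{align*}

\begin{lemma}\label{l1} a) The map $u_\beta$ is a $1$-cocycle of $G$. When $\beta$ runs through the primitives of $\xi$, it runs through all the cocycles in one class $[u]\in H^1(G,\Alt^3(T,M_\Q))$.\\
b) The alternating function $h_\beta$ satisfies \eqref{eq0}.\\
c) Suppose that $\alpha=0$. Let $u_n\in H^1(G,\Alt^3(T,M/2^n))$ be the image of $\xi$ under the Hochschild--Serre spectral sequence. Then $[u]$ is the image of $(u_n)_n$.\\
d) Suppose moreover that $u_n=0$ for all $n$ and that $\Alt^3(T,M_\Q)^G=0$. Then $u_\beta=0$ implies $h_\beta=0$.
\end{lemma}

\begin{proof} a) The first claim follows from the last relation in \eqref{eq3}. The primitives are the $\beta+\gamma$, where $\gamma$ is a $3$-cocycle on $T$. Putting $t=\alt(\gamma)$, we have $u_{\beta+\gamma}(g)=u_\beta(g)-(gt-t)$, and $t$ is arbitrary by \eqref{eq1}.

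b) Since $T$ is commutative, its bar complex is a differential graded algebra for the shuffle product $*$. We have $\alt(\beta)(a,b,c)=\beta([a]*[b]*[c])$. The chain $w=[a|a']*[b]*[c]$ has boundary
\[\partial w=([a]+[a']-[a+a'])*[b]*[c].\]
It is the signed sum of the $12$ permutations of $(a,a',b,c)$ in which $a$ precedes $a'$. Therefore
\[\beta(\partial w)=d\beta(w)=\phi(w)-\tfrac{12}{24}\alpha(a,a',b,c),\]
and $\phi(w)\in M$.

c) By \eqref{eq1}, there is a primitive $\beta_0$ with values in $M$. Subtracting its total differential from $\xi$, we get a cocycle whose components in $D^{0,4}$ and $D^{1,3}$ are $0$ and $(\psi_g-g\beta_0+\beta_0)$. So $u_{\beta_0}$ has values in $\Alt^3(T,M)$, and its reduction modulo $2^n$ represents $u_n$.

d) The cocycle $u_{\beta_0}$ is now the coboundary of an element of $\Alt^3(T,M)$. Adding to $\beta_0$ a cocycle with values in $M$, we may assume that $u_{\beta_0}=0$. If $u_\beta=0$ as well, the proof of a) shows that $\alt(\beta-\beta_0)$ is $G$-invariant, hence zero. Thus $\alt(\beta)=\alt(\beta_0)$ has values in $M$.
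\end{proof}

\subsection{A symbol} Let $\breve k$ be the completion of the maximal unramified extension of a finite extension $k$ of $\Q_2$. Let $O$ be its ring of integers and $I$ its absolute Galois group, which is the inertia group of $k$. Let $\Omega$ be the field of fractions of $O[[z_1,z_2,z_3]]$, and let $\Omega'$ be its compositum with an algebraic closure of $\breve k$. Then $\Gal(\Omega'/\Omega)=I$. Put $t_i=1+z_i$.

\begin{lemma}\label{l2} For any $n\ge 1$, the homomorphism
\[\Z/2^n\to H^3(\Omega',\Z/2^n(3)),\quad 1\mapsto (t_1)\cup(t_2)\cup(t_3)\]
has an $I$-invariant retraction.
\end{lemma}

\begin{proof} By the norm residue isomorphism \cite{voe}, the target is the Milnor $K$-group $K_3^M(\Omega')/2^n$. The Gauss valuation $v$ of $\Omega'$ has value group $\Q$, and its residue field $\kappa$ is the field of fractions of $\bar\F_2[[z_1,z_2,z_3]]$. The group $I$ preserves $v$ and acts trivially on $\kappa$.

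Any element of ${\Omega'}^*$ is a unit times a $2^n$-th power. Reducing this unit, we get an $I$-invariant homomorphism $f\mapsto \bar f$ from ${\Omega'}^*/2^n$ to $\kappa^*/2^n$. For $f\ne 0,1$ we have $\{\bar f,\overline{1-f}\}=0$ in $K_2^M(\kappa)/2^n$. Indeed, this is the Steinberg relation if $f$ and $1-f$ are units; one entry is $1$ if $v(f)>0$ or $v(1-f)>0$; and the symbol is $\{\bar f,-\bar f\}$ if $v(f)<0$. Thus we get an $I$-invariant homomorphism
\[K_3^M(\Omega')/2^n\to K_3^M(\kappa)/2^n.\]

The ring $\Z/2^n$ is self-injective, so it remains to show that the image of $s=\{t_1,t_2,t_3\}\in K_3^M(\kappa)$ has order $2^n$ in $K_3^M(\kappa)/2^n$. By Izhboldin \cite{izh}, the Milnor $K$-groups of a field of characteristic $2$ have no $2$-torsion. If the order were smaller, $s$ would therefore be divisible by $2$. But the homomorphism
\[K_3^M(\kappa)\to\kappa,\quad \{f_1,f_2,f_3\}\mapsto \det\Big(\frac{1}{f_i}\frac{\partial f_i}{\partial z_j}\Big)\]
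kills $2K_3^M(\kappa)$ and sends $s$ to $1/(t_1t_2t_3)$.
\end{proof}

\subsection{A lattice of type $D_4$}\label{s2.3} Let $R$ be the free abelian group with basis $e_0,e_1,e_2,e_3$, and let $W=\Hom(R,\Z)$. Let $\Phi\subset R$ be the set of the $12$ positive roots of $D_4$, namely $e_1,e_2,e_3$ and
\[p_\epsilon=e_0+\sum_{i=1}^3\epsilon_ie_i\quad (\epsilon\in\{0,1\}^3),\qquad m=2e_0+e_1+e_2+e_3.\]
Projectively, the $p_\epsilon$ are the vertices of a cube, $m$ is its centre and $e_1,e_2,e_3$ are the directions of its edges: this is Reye's configuration.

Let $(V,\theta)$ be a symplectic space of finite dimension over $\Q_2$. Suppose given vectors $x_r,y_r\in V$, for $r\in\Phi$, such that
\begin{equation}\label{eq4}
\theta(x_r,y_s)=\delta_{rs},\qquad \theta(x_r,x_s)=\theta(y_r,y_s)=0.
\end{equation}
For $J\subseteq\Phi$, let $L_J$ be the subspace spanned by the $x_r$ for $r\notin J$ and the $y_r$ for $r\in J$. For $w\in W$, put
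\[x(w)=\sum_{r\in\Phi}w(r)x_r.\]
Let $N$ be the subgroup of $V$ generated by the $y_r$ and by the vectors
\[y_{r,s}=\tfrac12(y_r+y_s-y_{r+s})\qquad (r,s,r+s\in\Phi).\]
It is a free abelian group. The $\Q$-linear map $y_r\mapsto r$ kills the $y_{r,s}$, hence induces a homomorphism $\pi:N\to R$, and
\begin{equation}\label{eq5}
\theta(x(w),y)=w(\pi y)\qquad (w\in W,\ y\in N).
\end{equation}

\begin{lemma}\label{l3} a) There is a self-dual $\Z_2$-lattice $T\subset V$ containing $x(W)$ and $N$.\\
b) For such a $T$, no alternating function $h:T^3\to\Q_2/\Z_2$ both satisfies \eqref{eq0} with $\alpha=\Pf$ and vanishes on $(T\cap L_J)^3$ for all $J\subseteq\Phi$.
\end{lemma}

\begin{proof} a) By \eqref{eq4} and \eqref{eq5}, $\theta$ is integral on $x(W)+N$. It remains so after adding a small enough lattice of $V$. Let $T$ be maximal among the lattices which contain $x(W)+N$ and on which $\theta$ is integral. If $z$ is in the dual lattice, $\theta$ is still integral on $T+\Z_2z$, since it is alternating. So $T$ is self-dual.

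b) Suppose that $h$ exists. The form $\Pf$ vanishes when three of its arguments lie in $x(W)$. For $y\in N$, the function $(w,w')\mapsto h(y,x(w),x(w'))$ is therefore bilinear and alternating. It defines an element $q(y)\in\Lambda^2R\otimes\Q_2/\Z_2$. By \eqref{eq0} and \eqref{eq5},
\[q(y+y')=q(y)+q(y')+\tfrac12\,\pi y\wedge\pi y'.\]
For $r=\sum r_ie_i\in R$, let
\[q_0(r)=\tfrac12\sum_{i<j}r_ir_j\,e_i\wedge e_j.\]
Then $q_0(r+r')\equiv q_0(r)+q_0(r')+\frac12 r\wedge r'$ modulo $\Lambda^2R$, so $q-q_0\circ\pi$ is a homomorphism. Since $N$ is free, it lifts to a homomorphism $\lambda:N\to\Lambda^2R\otimes\Q_2$.

Identify $\Lambda^4R$ with $\Z$. Let $r,s\in R$, let $J=\Phi\cap(\Q r+\Q s)$ and let $y\in N\cap L_J$. We claim that
\begin{equation}\label{eq6}
(\lambda(y)+q_0(\pi y))\wedge r\wedge s\in\Z_2.
\end{equation}
This is clear if $r\wedge s=0$. Otherwise, let $(w,w')$ be a basis of the annihilator of $r$ and $s$ in $W$. The linear form $\eta\mapsto\eta\wedge r\wedge s$ on $\Lambda^2R$ is an integer multiple of the evaluation at $(w,w')$. As $x(w)$ and $x(w')$ belong to $L_J$, we have $h(y,x(w),x(w'))=0$, which proves \eqref{eq6}.

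For $r\in\Phi$, define a linear form $\ell_r:R\to\Q_2$ by
\[\ell_r(s)=2\lambda(y_r)\wedge r\wedge s.\]
Note that $\ell_r(r)=0$. The coefficient of $e_1\wedge e_2\wedge e_3$ in $2q_0(r)\wedge r$ is $r_1r_2r_3$. So \eqref{eq6}, applied with $y=y_r$ and $s=e_0$, gives
\begin{equation}\label{eq7}
\ell_r(e_0)\equiv r_1r_2r_3\pmod{2\Z_2}.
\end{equation}
Applying it with $y=y_{r,s}$ and multiplying by $4$, we get
\begin{equation}\label{eq8}
\ell_r(s)-\ell_s(r)\equiv\ell_{r+s}(s)\pmod{4\Z_2}\qquad(r,s,r+s\in\Phi).
\end{equation}

Let $|\epsilon|=\epsilon_1+\epsilon_2+\epsilon_3$, and put $\ell=\sum_\epsilon(-1)^{|\epsilon|}\ell_{p_\epsilon}$. We first use the edges of the cube. If $\epsilon_i=0$, \eqref{eq8} for $(r,s)=(p_\epsilon,e_i)$ reads
\[\ell_{p_\epsilon}(e_i)-\ell_{p_\epsilon+e_i}(e_i)\equiv\ell_{e_i}(p_\epsilon).\]
Since $\sum_{\epsilon_i=0}(-1)^{|\epsilon|}p_\epsilon=0$, the alternating sum of these four congruences is $\ell(e_i)\equiv0\pmod{4\Z_2}$, for $i=1,2,3$.

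We now use the diagonals. For $|\epsilon|$ even and $\epsilon'=(1,1,1)-\epsilon$ we have $p_\epsilon+p_{\epsilon'}=m$, and \eqref{eq8} reads
\[\ell_{p_\epsilon}(m)-\ell_{p_{\epsilon'}}(m)\equiv\ell_m(p_{\epsilon'}).\]
The sum of the four $p_{\epsilon'}$ is $2m$, hence $\ell(m)\equiv0\pmod{4\Z_2}$.

As $2e_0=m-e_1-e_2-e_3$, it follows that $\ell(e_0)\in2\Z_2$. On the other hand, \eqref{eq7} gives
\[\ell(e_0)\equiv\sum_\epsilon\epsilon_1\epsilon_2\epsilon_3=1\pmod{2\Z_2},\]
a contradiction.
\end{proof}

(The shape of this parity argument is that of Mermin's in \cite{mermin}.)

\section{Proof of Theorem \ref{t3}}\label{s3}

We apply \S\ref{s2.1} with $M=\Z_2(2)$. Using \eqref{eq2}, choose a cocycle $\xi$ representing the classes $\cl_n(Z)$, and a primitive $\beta$ of $\xi$. The associated form $\alpha$ is the class of $Z$.

The cocycle $\xi-[-1]^*\xi$ represents the classes of $Z-[-1]^*Z$, and admits the primitive $\beta-[-1]^*\beta$. Since $[-1]^*$ acts by $-1$ on $\Alt^3$, the corresponding $1$-cocycle is $2u_\beta$. By Lemma \ref{l1} c),
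\[2[u]=\AJ(Z-[-1]^*Z).\]
Thus the restriction of $u_\beta$ to $U$ is a coboundary. Any linear form on $U$ extends to $\Lambda^3V$, so by Lemma \ref{l1} a) we may choose $\beta$ in such a way that
\begin{equation}\label{eq9}
u_\beta(g)_{|U}=0\quad\text{for all }g\in G.
\end{equation}
Let $h=h_\beta$. It satisfies \eqref{eq0} by Lemma \ref{l1} b).

Let $(a,b,c)$ be a multiplicative triple with $a\wedge b\wedge c\in U$. Choose an embedding and a field $k$ as in the definition, and take the notation of Lemma \ref{l2}. We have a homomorphism $I\to G$, and the map
\[\rho:T':=\Z_2(1)^3\to T\]
which sends the standard basis to $(a,b,c)$ is $I$-equivariant. Let $\xi'$ and $\beta'$ be the pull-backs of $\xi$ and $\beta$ to $(T',I)$. We want to apply Lemma \ref{l1} d) to them. We have $\Alt^4(T',M)=0$; the module $\Alt^3(T',M_\Q)=\Q_2(-1)$ has no $I$-invariants; and $u_{\beta'}=0$ by \eqref{eq9}. It remains to prove that the classes
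\[u'_n\in H^1(I,H^3(T',\Z/2^n(2)))\]
attached to $\xi'$ vanish. This will give $h(a,b,c)=0$.

Let $A_O$ be the abelian scheme over $O$ which extends $A_{\breve k}$, and let $\hat A$ be its formal group. By Tate \cite[Th.~4]{tate}, the Tate module functor is fully faithful on $2$-divisible groups over $O$. So $\rho$ comes from a homomorphism $\mu_{2^\infty}^3\to A_O[2^\infty]$. Its source is connected, and connected $2$-divisible groups are equivalent to divisible formal Lie groups \cite[Prop.~1]{tate}. We therefore get a homomorphism $f:\hat\G_m^3\to\hat A$ over $O$. Let
\[P=f(t_1,t_2,t_3)\in A_O(O[[z_1,z_2,z_3]])\subset A(\Omega).\]

Choose compatible systems of $2^n$-th roots of the $t_i$. They lie in finite local extensions of $O[[z_1,z_2,z_3]]$, and their images under $f$ form a compatible system of $2^n$-division points of $P$. Hence the Kummer cocycle of $P$ is the image under $\rho$ of that of $(t_1,t_2,t_3)$. In other words, the homomorphism induced by $P:\Spec\Omega\to A$ factors as
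\[\Gal(\bar\Omega/\Omega)\to T'\rtimes I\to T\rtimes G.\]

Now $P^*\cl_n(Z)=0$, because the cycle class commutes with pull-backs and $CH^2(\Spec\Omega)=0$. The first arrow above is a morphism of extensions of $I$. By functoriality of the Hochschild--Serre spectral sequence, in which $E_\infty^{1,3}\subseteq E_2^{1,3}$, the class $u'_n$ dies in $H^1(I,H^3(\Omega',\Z/2^n(2)))$. But the map
\[H^3(T',\Z/2^n(2))\to H^3(\Omega',\Z/2^n(2))\]
is the twist by $\Z_2(-1)$ of the map in Lemma \ref{l2}, so it is a split injection of $I$-modules. Therefore $u'_n=0$. \qed

\section{A Shimura curve; proofs of Theorems \ref{t1} and \ref{t2}}\label{s4}

\subsection{The construction}\label{s4.1} Choose a prime $p$ which splits completely in $\Q(\mu_{13},2^{1/13})$, and let $F$ be the subfield of degree $13$ of $\Q(\mu_p)$. It is totally real and Galois over $\Q$. The prime $2$ splits completely in $F$, since it is a $13$-th power modulo $p$.

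Choose an odd prime $l$ which also splits completely in $F$. By weak approximation, there is a totally negative $\Delta\in F$ which is a square at all places above $2$, has valuation $1$ at one place above $l$, and is a unit at the other places above $l$. Then $E=F(\sqrt\Delta)$ is a CM field of degree $26$ in which $2$ splits completely. The set $\Sigma=\Hom(E,\Qb)$ consists of $13$ pairs of complex conjugate embeddings, which we index by $\Phi\cup\{\infty\}$:
\[\Sigma=\{\sigma_r,\bar\sigma_r\mid r\in\Phi\cup\{\infty\}\}.\]
The valuations above $l$ show that the $13$ conjugates of $\Delta$ are independent in $F^*/2$. By Kummer theory:
\begin{itemize}
\item[$(*)$] For any $J\subseteq\Phi$, there is a $\gamma_J\in\Gal(\Qb/F)$ which exchanges $\sigma_r$ and $\bar\sigma_r$ for $r\in J$, and fixes the other elements of $\Sigma$.
\end{itemize}

Take a hermitian form on $E^2$ which is definite at the real places indexed by $\Phi$ and indefinite at the remaining one. Let $S$ be a connected component over $\Qb$ of the associated PEL Shimura variety, at a neat level (\cite{shimura}, \cite[\S\S5 and 8]{kottwitz}). It is a smooth curve, and it is projective since the form is anisotropic. It carries a polarised abelian scheme $\sB\to S$ of relative dimension $26$, with an action of $\sO_E$ on which the Rosati involution is complex conjugation. The monodromy group of $H_1(\sB_s,\Q)=E^2$ is an arithmetic subgroup of $R_{F/\Q}\SU$, where $\SU$ is the special unitary group of the form. After exchanging some $\sigma_r$ with $\bar\sigma_r$, the multiplicities of the embeddings in $\Lie\sB$ are
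\begin{equation}\label{eq10}
2\text{ for }\sigma_r,\quad 0\text{ for }\bar\sigma_r\quad(r\in\Phi),\qquad 1\text{ for }\sigma_\infty\text{ and }\bar\sigma_\infty.
\end{equation}

Let $\bar K$ be an algebraic closure of $\Qb(S)$ and let $B=\sB_{\bar K}$. Let $V$ be the rational $2$-adic Tate module of $B$, and $\theta$ the symplectic form on $V$ given by the polarisation. Fix an embedding $\iota:\Qb\to\Qb_2$. Each $\iota\sigma$ maps $E$ into $\Q_2$, so
\[V=\bigoplus_{\sigma\in\Sigma}V_\sigma,\qquad\dim V_\sigma=2,\]
where $E$ acts on $V_\sigma$ through $\iota\sigma$. The form $\theta$ puts $V_\sigma$ and $V_{\bar\sigma}$ in duality, and $V_\sigma$ is orthogonal to $V_\tau$ for $\tau\ne\bar\sigma$. For $r\in\Phi$, choose $x_r\in V_{\sigma_r}$ and $y_r\in V_{\bar\sigma_r}$ with $\theta(x_r,y_r)=1$. Then \eqref{eq4} holds. Let $T$ be a lattice as in Lemma \ref{l3} a).

Choose also a self-dual lattice in the rational Tate module of $B$ at each odd prime dividing the degree of the polarisation. Together with $T$, these lattices define an abelian variety $A$ over $\bar K$ and a quasi-isogeny $A\to B$, under which the polarisation of $B$ pulls back to a principal polarisation. The $2$-adic Tate module of $A$ is $(T,\theta)$. Let $\sO=E\cap\End(A)$, an order of $E$.

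All these data are defined over the function field of a smooth projective curve $C$, finite over $S$. Being isogenous to $B$, the variety $A$ extends to a principally polarised abelian scheme $\sA\to C$ with an action of $\sO$. We descend everything to a number field $k_0$, and write $K_0=k_0(C)\subset\bar K$.

Finally, we let
\[U=\bigoplus V_\sigma\wedge V_{\sigma'}\wedge V_{\sigma''}\subset\Lambda^3V,\]
where the sum is over the sets $\{\sigma,\sigma',\sigma''\}$ whose elements belong to three different pairs, all indexed by $\Phi$. This subspace is stable under $\Gal(\bar K/K_0)$, and
\begin{equation}\label{eq11}
\Lambda^3L_J\subseteq U\quad\text{for all }J\subseteq\Phi.
\end{equation}

\subsection{Multiplicative triples} From now on, $K\subset\bar K$ is a finite extension of $K_0$ and $G=\Gal(\bar K/K)$.

\begin{lemma}\label{l4} For any embedding of $K$ into a complete discretely valued field $k$, $A_k$ and $B_k$ have potentially good reduction.
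\end{lemma}

\begin{proof} We may assume that $B_k$ has split semi-stable reduction. The character group $X$ of the toric part is an $\sO_E$-module of rank $\le26$ over $\Z$, hence of rank $0$ or $26$. In the second case, $B_k$ is uniformised by the torus with character group $X$. Then $\Lie B_k=\Hom(X,k)$ is free of rank $1$ over $E\otimes k$, which contradicts \eqref{eq10}.
\end{proof}

\begin{prop}\label{p1} For any $J\subseteq\Phi$, all triples in $T\cap L_J$ are multiplicative for $A_K$.
\end{prop}

\begin{proof} Since $\Qb_2$ is transcendental over $\Q$, the embedding $\iota\gamma_J$ of $\Qb$ extends to an embedding $\bar K\to\Qb_2$. The image of the finitely generated field $K$ lies in a finite extension $k$ of $\Q_2$. By Lemma \ref{l4}, we may assume that $A_k$ and $B_k$ have good reduction.

As $\sO_E\otimes\Z_2=\Z_2^\Sigma$, the $2$-divisible group of the good model of $B_k$ is a product of groups $\mathcal{G}_\sigma$ of height $2$, with rational Tate modules $V_\sigma$. The dimension of $\mathcal{G}_\sigma$ is the multiplicity of $\iota\sigma$ in $\Lie B_k$. By \eqref{eq10}, it equals $2$ if $\sigma=\gamma_J\sigma_r$ with $r\in\Phi$. For these $\sigma$ the Cartier dual of $\mathcal{G}_\sigma$ is étale, so inertia acts on $V_\sigma$ by $\chi$. By $(*)$, these $\sigma$ are the $\sigma_r$ for $r\in\Phi-J$ and the $\bar\sigma_r$ for $r\in J$. The sum of the corresponding $V_\sigma$ contains $L_J$.
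\end{proof}

\subsection{Vanishing of Abel--Jacobi classes}

\begin{prop}\label{p2} For any homologically trivial cycle $Z$ of codimension $2$ on $A_K$, the class $\AJ(Z)$ maps to $0$ in $H^1(G,\Hom(U,\Q_2(2)))$.
\end{prop}

\begin{proof} Let $G'=\Gal(\bar K/K\Qb)$, a normal subgroup of $G$. Its image in $\mathbf{GL}(V)$ contains a subgroup of finite index of the monodromy group of $\sB$. The group $R_{F/\Q}\SU$ is almost $\Q$-simple and its group of real points is not compact, so its arithmetic subgroups are Zariski dense \cite{borel}. Over $\Q_2$ it becomes $\prod_r\SL(V_{\sigma_r})$, and each summand of $U$ is the tensor product of the standard representations of three different factors. Hence $\Hom(U,\Q_2(2))^{G'}=0$. By the inflation-restriction sequence, it is enough to prove the statement after restricting to $G'$.

The field $K\Qb$ is the function field of a smooth projective curve $C'$ over $\Qb$, finite over $C$. Let $X=\sA\times_CC'$, a smooth projective variety, and let $f:X\to C'$ be the projection. Since $\sO$ is Zariski dense in $E\otimes\C=\C^\Sigma$, we may choose $\nu\in\sO$ such that distinct monomials of degree $\le4$ in the $\sigma(\nu)$, $\sigma\in\Sigma$, have distinct values. We view $\nu$ as an endomorphism of $X$ over $C'$.

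Let us determine the possible eigenvalues of $\nu^*$ on $H^2(X,\Omega^2_X)$. Put $\omega=f_*\Omega^1_{X/C'}$ and $\omega'=R^1f_*\sO_X$. We have $R^jf_*\sO_X=\Lambda^j\omega'$ and an exact sequence
\[0\to f^*\Omega^1_{C'}\to\Omega^1_X\to f^*\omega\to0.\]
With the Leray spectral sequence, they provide a $\nu^*$-stable filtration of $H^2(X,\Omega^2_X)$ whose graded pieces are subquotients of the spaces
\[H^{2-j}(C',\Omega_{C'}^{2-i}\otimes\Lambda^i\omega\otimes\Lambda^j\omega'),\qquad i,j\le2.\]
So each eigenvalue is a product of at most two factors $\sigma(\nu)$ with $\sigma$ occurring in $\omega$, and at most two with $\sigma$ occurring in $\omega'$. Every $\sigma$ has multiplicity $2$ in $\omega\oplus\omega'$. By \eqref{eq10}, the $\sigma_r$ for $r\in\Phi$ do not occur in $\omega'$. By the choice of $\nu$, it follows that no number
\begin{equation}\label{eq12}
\sigma_r(\nu)\sigma_{r'}(\nu)\sigma_{r''}(\nu)\qquad(r,r',r''\in\Phi)
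\end{equation}
is an eigenvalue of $\nu^*$ on $H^{2,2}(X_\C)$.

Let $Q\in\Z[t]$ be a nonzero scalar multiple of the characteristic polynomial of $\nu^*$ on the $\Q$-vector space $H^4(X(\C),\Q)\cap H^{2,2}$. It does not vanish at the numbers \eqref{eq12}, hence not at their Galois conjugates. By $(*)$, the eigenvalues of $\nu$ on $U$ are the images under $\iota$ of such conjugates. Therefore $Q(\nu^*)$ is invertible on $\Hom(U,\Q_2(2))$.

Let $\sZ$ be the closure of $Z_{K\Qb}$ in $X$. The class of $Q(\nu^*)\sZ$ in $H^4(X(\C),\Z)$ is torsion. Multiplying $Q$ by an integer, we may assume that it is $0$. By the comparison theorem, the class of this cycle in $H^4(X,\Z/2^n(2))$ is $0$ for all $n$. Restricting to the generic fibre of $f$, we find that $Q(\nu^*)\AJ(Z)$ restricts to $0$ on $G'$. Since $Q(\nu^*)$ is invertible on $\Hom(U,\Q_2(2))$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{t1}} Suppose that $Z$ is a cycle of codimension $2$ on $A$ whose class $\alpha$ is congruent to $\theta^2/2=\Pf$ modulo $2$. It is defined over a finite extension $K$ of $K_0$. By Proposition \ref{p2} applied to $Z-[-1]^*Z$, the hypothesis of Theorem \ref{t3} is satisfied. Let $h$ be the resulting function. Identity \eqref{eq0} only depends on $\alpha$ modulo $2$, so it holds with $\Pf$ in place of $\alpha$. By \eqref{eq11} and Proposition \ref{p1}, $h$ vanishes on $(T\cap L_J)^3$ for all $J$. This contradicts Lemma \ref{l3} b). \qed

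\subsection{Proof of Theorem \ref{t2}} We begin with b). The given field contains a copy of $\bar K\simeq\overline{\Q(t)}$. By spreading out and specialising, the image of the cycle class map modulo $2$ does not change under extensions of algebraically closed fields. So the conclusion of Theorem \ref{t1} holds over this field. It also holds for the product of $A$ with $g-26$ elliptic curves, with the product polarisation, as one sees by restricting to $A\times\{0\}$. This deals with $\theta^2/2$.

The passage to $1$-cycles is well known (cf.\ \cite{bdgf}). Let $*$ now denote the Pontrjagin product. If $Y$ is an irreducible curve in an abelian variety, the cohomology class $[Y]^{*j}/j!$ is algebraic: it is the direct image of the $j$-th symmetric power of the normalisation of $Y$. By the multinomial formula, if $z$ is a $\Z_2$-linear combination of classes of curves, then $z^{*j}/j!$ is a $\Z_2$-linear combination of algebraic classes. But for $z=\theta^{g-1}/(g-1)!$ we have
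\[z^{*(g-2)}/(g-2)!=\theta^2/2\]
by Beauville \cite[p.~249, Cor.~2]{beauville}. This proves b).

In a), the point $s$ lies over the generic point of $C$, so $\sA_s$ is the base change of $A$ under an embedding $\bar K\to\C$. Odd integers are invertible in $\Z_2$, so the first claim follows from the above by comparing Betti and $2$-adic cohomology. Finally, the integral Hodge conjecture for $1$-cycles holds for products of Jacobians by Beckmann and de Gaay Fortman \cite{bdgf}, and it passes to direct factors. \qed

\section{Remarks and questions}\label{s5}

\begin{rk}\label{r1} The transcendental parameter is only used in Proposition \ref{p2}. Indeed, let $s\in C(\Qb)$ and identify the Tate module of $\sA_s$ with $T$ by specialisation. Lemma \ref{l4} and Proposition \ref{p1} hold for $\sA_s$, with the same proofs. Theorem \ref{t3} and Lemma \ref{l3} then give the following statement: if a cycle $Z$ on $\sA_s$ has class $\theta^2/2$ modulo $2$, then $\AJ(Z-[-1]^*Z)$ has a nonzero restriction to $U$ over every sufficiently large number field.
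\end{rk}

\begin{qn} Does the integral Hodge conjecture fail for some abelian variety over $\Qb$?

By Remark \ref{r1}, it would be enough to prove the analogue of Proposition \ref{p2} for one algebraic fibre. We see no reason for this analogue to hold. Over $\bar\F_p$, Schoen has shown that the Tate conjecture for divisors on surfaces implies the integral $l$-adic Tate conjecture for $1$-cycles, for $l\ne p$ \cite{schoen}.
\end{qn}

\begin{qn} What is the smallest dimension of a counterexample over $\overline{\Q(t)}$? The number $26=2(12+1)$ comes from the $12$ roots in Lemma \ref{l3} and from the indefinite place. In particular, is there a counterexample which is the intermediate Jacobian of a cubic threefold? As in \cite{egfs}, a cubic whose minimal class is not algebraic would fail to be stably rational.
\end{qn}

\end{document}
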